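# A power saving in the shape theorem for first-passage percolation on random geometric graphs and on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Lima and Valesin proved a shape theorem with relative error $t^{-1/2}\log t$ for first-passage percolation on supercritical random geometric graphs. We improve the error to $t^{-1/2-\varepsilon}$ and the variance bound to $\|x\|^{1-2\varepsilon}$. This holds in every dimension $d\ge2$, under weaker assumptions on the weights, with $\varepsilon>0$ depending only on $d$. The proof uses neither rotational invariance nor any curvature of the limit shape. It therefore gives the same bounds, unconditionally and in all directions, for standard first-passage percolation on $\mathbb Z^d$ with enough moments. This answers a question of Kesten.

## 1. Introduction

### 1.1 Models

Let $d\ge 2$. Write $\|\cdot\|$ for the Euclidean norm and $B(x,s)$ for Euclidean balls. We put i.i.d. weights $\tau_e\ge0$, distributed as $\tau$, on the edges of one of two graphs.

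* **Random geometric graph (RGG).** The vertices form a Poisson process on $\mathbb R^d$, of intensity $1$ without loss of generality. Two vertices are joined if they are within distance $\rho$, where $\rho$ is supercritical. We assume $\mathbb P(\tau=0)<1/\operatorname{vol}B(0,\rho)$.
* **Lattice.** The graph is $\mathbb Z^d$, and we put $\rho=1$. We assume $\mathbb P(\tau=0)<p_c(\mathbb Z^d)$, the bond percolation threshold.

Let $\mathcal C$ be the infinite component and $q(x)$ its vertex nearest to $x\in\mathbb R^d$. The passage time $T(x,y)$ is the infimum of the weights of paths from $q(x)$ to $q(y)$. When $\tau$ has enough moments, the time constant $\mu(x)=\lim T(0,nx)/n$ is a norm [10, 16]. For the RGG it is a multiple of $\|x\|$.

### 1.2 Previous results

**Random geometric graphs.** De Lima and Valesin [13] assume that $\mathbb P(\tau=0)=0$ and that $\tau$ has an exponential moment. They prove the shape theorem with relative error $t^{-1/2}\log t$. At distance $n$, they bound the variance by $Cn\log n$, the bias $\mathbb ET-\mu$ by $C\sqrt n\log n$, and the wandering of geodesics by $n^{3/4+o(1)}$.

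**The lattice.** Kesten [17] proved $\operatorname{Var}T\le Cn$ and asked for a bound $n^{1-\varepsilon}$ (see also [4, Question 13]). The best unconditional bound has been $Cn/\log n$. It is due to Benjamini, Kalai and Schramm [8] and was extended in [7, 11]. Alexander [1] bounded the bias by $C\sqrt n\log n$, and this was improved to $C\sqrt{n\log n}$ in [12, 20].

**Power savings.** Basu, Sidoravicius and Sly [6], building on [5], obtained $\operatorname{Var}T\le n^{1-\varepsilon}$ for planar rotationally invariant Riemannian metrics. Armstrong and Bou-Rabee [2] proved exponential concentration of $T-\mu$ on a scale $n^{1/2-\varepsilon}$ in all dimensions, for rotationally invariant metrics with a local density bounded above and below. These theorems do not cover the RGG. For the lattice, the companion paper [3] obtains a power saving in directions where $\mu$ satisfies a nondegenerate $C^{2,\alpha}$ condition. As noted in [2], this condition is not known for any weight distribution, and Kesten's question remained open.

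### 1.3 New results

**Theorem 1.** *There are $\varepsilon>0$ and $p<\infty$, depending only on $d$, with the following property. In either model, if $\mathbb E\tau^p<\infty$, there is a constant $C$ such that:*

*(a) For $n\ge1$,*
$$\mathbb P\Big(\sup_{x,y\in B(0,n)}|T(x,y)-\mu(y-x)|>Cn^{1/2-\varepsilon}\Big)\le Cn^{-10}.$$

*(b) With $\mathcal B=\{\mu\le1\}$, almost surely, for all large $t$,*
$$(1-Ct^{-1/2-\varepsilon})\,\mathcal B\subset \tfrac1t\{x:T(0,x)\le t\}\subset(1+Ct^{-1/2-\varepsilon})\,\mathcal B .$$

*(c) For $\|x\|\ge1$, we have $\operatorname{Var}T(0,x)\le C\|x\|^{1-2\varepsilon}$ and $|\mathbb ET(0,x)-\mu(x)|\le C\|x\|^{1/2-\varepsilon}$.*

*(d) For the RGG and $\|x\|\ge 1$, with probability at least $1-C\|x\|^{-10}$, every geodesic from $q(0)$ to $q(x)$ stays within distance $C\|x\|^{3/4-\varepsilon/2}$ of the segment $[0,x]$.*

The $\varepsilon$ given by the proof is very small, and $p$ is very large.

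We deduce Theorem 1 from a general statement. Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be an *environment* of i.i.d. elements of a standard Borel space. A *step* is a pair $(a,b)$ of points of $\mathbb R^d$ with $\|a-b\|\le1$. A *path* is a finite sequence of points in which consecutive points form steps. Each step has a cost $c_\omega(a,b)=c_\omega(b,a)$, and $T_\omega(u,v)$ is the infimum of the total costs of paths from $u$ to $v$. We assume that $c$ and $T$ are jointly Borel and that the infimum is attained. Minimizing paths are called *geodesics*.

We call $T$ a **local metric with parameter $\Lambda\ge2$** if, for every $\omega$:

* **(L1)** $c_{\omega_{\cdot+z}}(a,b)=c_\omega(a+z,b+z)$ for $z\in\mathbb Z^d$, and $c_\omega(a,b)$ depends only on the $\omega_z$ with $\|z-a\|\le\Lambda$;
* **(L2)** $0\le c_\omega\le\Lambda$, and every path whose endpoints are at Euclidean distance at least $1$ costs at least $1$.

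**Theorem 2.** *There are $\varepsilon_0>0$ and $C$, depending only on $d$, with the following property. For every local metric with parameter $\Lambda$ there is a norm $\mu$ such that, for $n\ge1$, $\|v-u\|\le n$ and $t>0$,*
$$\mathbb P\big(|T(u,v)-\mu(v-u)|>t\,C\Lambda^Cn^{1/2-\varepsilon_0}\big)\le e^{1-t}.$$

After a rescaling of time, this includes the Riemannian metrics of [2, 6] with continuous density, now without rotational invariance: take $c$ to be the Riemannian distance. To treat the RGG we need both that $\varepsilon_0$ does not depend on $\Lambda$ and that the prefactor is polynomial in $\Lambda$.

### 1.4 Method

Cut space into parallel slabs, at $J$ nested scales. Let $V_j$ be the Efron–Stein bound on the variance obtained by resampling the slabs of scale $j$. The Hoeffding decomposition gives $V_{j+1}\le\frac12V_j+\frac12W_j$, where $W_j$ collects the terms that involve exactly one small slab inside a large one.

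We show that $W_j$ is negligible. Sliding a large slab sideways barely changes the passage time. After a random slide the position of the geodesic is uniform, and by Bessel's inequality only few of the small slabs can individually predict it. The total gain is $2^{-J}$, while all losses are polynomial in $J$.

Two devices replace curvature. We measure displacements with convex bodies built from $\mu$ itself (§3). We also compare an environment with one in which a slab has been inserted or deleted (§5).

Several ingredients come from earlier work. Induction on scales with chaining follows [2, 5, 6], and averaging over translations comes from [8]. The treatment of the bias uses Alexander's convex hull argument [1] and a midpoint argument as in Tessera [20]. Section 4 is in the spirit of Ganguly and Hegde [14]. Adding expensive shortcuts in §7 follows [13, 15].

## 2. Preliminaries

In §§2–6, $T$ is a local metric with parameter $\Lambda$. Constants $C,c>0$ depend only on $d$ and may change from line to line. We complete all probability spaces and select geodesics measurably.

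Cut a path each time it reaches Euclidean distance at least $1$ from the previous cut point. By (L2), a path of cost $a$ is covered by at most $a+1$ Euclidean unit balls, and
$$\lfloor\|v-u\|/2\rfloor\le T(u,v)\le\Lambda\lceil\|v-u\|\rceil.\tag{2.1}$$
The function $h(z)=\mathbb ET(0,z)$ is symmetric and subadditive on $\mathbb Z^d$. Hence $\mu(z)=\lim h(nz)/n$ extends to a norm with $\frac12\|x\|\le\mu(x)\le\Lambda\|x\|$.

**For vectors we write $|x|=\mu(x)$. In §§2–6, lengths and distances refer to this norm** unless they are called Euclidean. Put
$$X(u,v)=T(u,v)-|v-u|,\qquad \Delta(z)=h(z)-|z|\ge0,\qquad \bar\Delta(r)=\max_{z\in\mathbb Z^d,\,|z|\le r}\Delta(z).$$
A *unit functional* is a linear $\ell$ with $\max_{|x|\le1}\ell(x)=1$. It *supports* $x$ if $\ell(x)=|x|$.

Fix $H=C_0\Lambda^{C_0}$, with $C_0=C_0(d)$ large, as a bound for all microscopic quantities. In particular:

* steps have length at most $H$;
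* the cost of a step depends only on sites within distance $H$ of each of its endpoints;
* $T(u,v)\le H(1+|v-u|)$;
* moving $u$ or $v$ by Euclidean distance at most $\sqrt d$ changes $T(u,v)$ and $|v-u|$ by at most $H$.

**Lemma 2.1.** *Let $\alpha,r>0$. Suppose that for every unit functional $\ell$ there is $z\in\mathbb Z^d\setminus\{0\}$ with $|z|\le r$ and $h(z)\le(1+\alpha)\ell(z)$. Then $\Delta(x)\le\alpha|x|+\bar\Delta((d+1)r)$ for all $x\in\mathbb Z^d$.*

*Proof.* By separation, the convex hull of the points $z/h(z)$ with $0<|z|\le r$ contains the ball of radius $1/(1+\alpha)$. By Carathéodory's theorem, $x=\sum_{i=0}^da_iz_i$ with $a_i\ge0$, $|z_i|\le r$ and $\sum a_ih(z_i)=(1+\alpha)|x|$. The vector $x'=\sum(a_i-\lfloor a_i\rfloor)z_i$ lies in $\mathbb Z^d$ and has length at most $(d+1)r$. Since $|z_i|\le h(z_i)$,
$$h(x)\le\sum\lfloor a_i\rfloor h(z_i)+|x'|+\Delta(x')\le(1+\alpha)|x|+\Delta(x').\qquad\square$$

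**Lemma 2.2.** *Let $r\ge1$, $|v-u|\le r$ and $t>0$, and let $\mathsf m$ be a median of $T(u,v)$. Then*
$$\mathbb P(|T(u,v)-\mathsf m|>tH\sqrt r)\le4e^{-t^2},\tag{2.2}$$
$$\mathbb P(|X(u,v)|>tHr^{3/5})\le e^{1-t}.\tag{2.3}$$

*Proof.* Let $K,K_1$ denote numbers of the form $C\Lambda^C$. By (2.1), $T(u,v)$ depends on finitely many sites. The set $Z(\omega)$ of sites within Euclidean distance $\Lambda$ of the geodesic has at most $Kr$ elements. For every $\omega'$,
$$T_{\omega'}(u,v)\le T_\omega(u,v)+K\,\#\{z\in Z(\omega):\omega'_z\ne\omega_z\}.$$
Indeed, follow the geodesic. On entering $B(z,\Lambda)$ for a changed site $z$, go straight to the point following the last visit to that ball, or to $v$ if there is none.

Talagrand's convex distance inequality [19, Theorem 4.1.1] says that $\mathbb P(\mathcal A)\,\mathbb P(d_{\rm conv}(\omega,\mathcal A)\ge s)\le e^{-s^2/4}$ for product measures. Taking $\mathcal A=\{T\ge a+s\}$ gives
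$$\mathbb P(T\le a)\,\mathbb P(T\ge a+s)\le e^{-s^2/(Kr)}.$$
This proves (2.2) with $K$ in place of $H$, and also $|\mathsf m-\mathbb ET|\le K\sqrt r$. For (2.3), it remains to show that $\bar\Delta(r)\le Kr^{3/5}$.

Suppose $h(z)\le2r$. Geodesics from $0$ to $z$ lie in $B(0,Kr)$. With positive probability, $|T(y,y')-h(y'-y)|\le Kr^{3/5}$ for all lattice points $y,y'$ in a slightly larger ball. Take a lattice point $y$ next to the place where the geodesic has used half of its cost. Then
$$h(y),\ h(z-y)\le r+s(r),\qquad\text{where } s(r)=K_1r^{3/5}.$$

For a unit functional $\ell$, put $a(r)=\max\{\ell(z):h(z)\le r\}$. We have shown that $a(2r)\le2a(r+s(r))$. Also $a(r)/r\to1$, by the definition of $\mu$ and the density of rational directions.

Let $\tilde a(r)=a(r+10s(r))$ and $r\ge r_0=(10K_1)^{5/2}$, so that $10s(r)\le r$. Since $6\cdot2^{3/5}<10$,
$$\tilde a(2r)\le2a(r+6s(2r))\le2\tilde a(r).$$
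Iterating gives $\tilde a(r)\ge r$. So some $z$ has $\ell(z)\ge r$ and $|z|\le h(z)\le r+10s(r)\le 2r$. Lemma 2.1 now gives
$$\bar\Delta(4(d+1)r)\le Cs(r)+\bar\Delta(2(d+1)r)\qquad(r\ge r_0).$$
Sum over dyadic scales, and use (2.1) at scales of order $r_0$ and below. $\square$

## 3. The bootstrap hypothesis and uniform estimates

Let $\theta\in(0,\frac14]$, $\chi\in[\frac9{20},\frac12)$, $\kappa\in(0,1]$ and $A\ge H$. Put $\sigma(r)=A(r^\chi+\kappa r^{3/4})$, so that
$$k^\chi\sigma(r)\le\sigma(kr)\le k^{3/4}\sigma(r)\qquad(k\ge1).\tag{3.1}$$
Consider the hypothesis
$$\mathbb P(|X(u,v)|>t\sigma(r))\le e^{1-t^\theta}\quad\text{for all }t>0,\ r\ge1,\ |v-u|\le r.\tag{$\mathrm H_A$}$$
By (2.3), it holds for $A\ge H/\kappa$. This is the only purpose of the term $\kappa r^{3/4}$.

**Proposition 3.1.** *There are $\theta$, $\chi<\frac12$ and $C_1$, depending only on $d$, such that $(\mathrm H_A)$ implies $(\mathrm H_{A/2})$ for all $\kappa\in(0,1]$ and $A\ge C_1H^2$.*

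We assume $(\mathrm H_A)$ until this is proved in §6. Constants called *absolute* depend on no parameter, in particular not on $\theta$. Constants $C_\theta$ depend on $d$ and $\theta$.

### 3.1 Convex bodies adapted to the norm

For $S>0$, define
$$D(x,S)=\{y:|x+y|+|x-y|\le2|x|+2S\}.$$
This is a symmetric convex body. It contains $x$ and the ball of radius $S$, and it lies in the ball of radius $|x|+S$. The first three facts below follow directly from the triangle inequality, and the fourth from a volume comparison.

* **(G1)** $D(ax,aS)=aD(x,S)$, and $D(\beta x,S')\subset aD(x,S)$ if $0\le\beta\le a$ and $S'\le aS$.
* **(G2)** If $\sum z_i=x$ and $\sum|z_i|\le|x|+S$, then $\sum\pm z_i\in D(x,S)$ for all choices of signs.
* **(G3)** If $\ell$ supports $x$, then $e(z)=|z|-\ell(z)$ is nonnegative and sublinear, and $e(\eta x+y)\le2\eta S$ for $y\in\eta D(x,S)$.
* **(G4)** $aD(x,S)$ is covered by $(1+2a/\eta)^d$ translates of $\eta D(x,S)$ with centres in $aD(x,S)$.

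Given $\ell$, we write
$$T^\ell(u,v)=T(u,v)-\ell(v-u)=X(u,v)+e(v-u).$$
This function satisfies the triangle inequality.

### 3.2 Chaining

The next lemma compares $T$ with the norm uniformly over endpoints, at the price of a small displacement $g$. The number of events in the union bound does not grow with $|x|$ at any fixed depth of the chaining.

**Lemma 3.2.** *Let $R=|x|$, $0<S\le R$, $D=D(x,S)$, $\eta\in[1/R,1]$, $g=\eta x$, $o\in\mathbb R^d$ and $t>0$. With probability at least $1-C_\theta\eta^{-2d}e^{-t^\theta}$, for all $u,v\in o+100D$,*
$$T(u,v)\le|v-u-g|+|g|+\operatorname{err}(v-u),\tag{3.2}$$
$$T(u,v)\ge|v-u+g|-|g|-\operatorname{err}(v-u).\tag{3.3}$$
*Here $\operatorname{err}(z)=C_2\big(\eta S+t\sigma(|z|+\eta R)\big)$, with $C_2$ absolute.*

*Proof.* We may assume $t\ge1$. Let $\ell$ support $x$. Put $\eta_i=2^{-i}\eta/4$, and let $i_*\ge0$ be the first index with $\eta_{i}R\le1$. By (G4), there are sets $\mathcal N_i$ of at most $C(2^i/\eta)^d$ points such that each $u\in o+100D$ has some $u_i\in\mathcal N_i$ with $u-u_i\in\frac14\eta_iD$. Put $u_i^\pm=u_i\pm\eta_ix$.

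The vectors $u_i^+-u_{i+1}^+$ and $u_{i+1}^--u_i^-$ lie in $\eta_{i+1}(x+D)$. So they have length at most $2\eta_iR$ and, by (G3), $e$-value at most $\eta_iS$. Consider the event that, for all $u,v$ and all $i<i_*$,
$$|X(u_i^\pm,u_{i+1}^\pm)|\le2^{i/4}t\sigma(2\eta_iR),\qquad |X(u_0^\pm,v_0^\mp)|\le t\sigma\big(\max(1,|v_0^\mp-u_0^\pm|)\big).$$
By $(\mathrm H_A)$, it fails with probability at most
$$C\eta^{-2d}\sum_{i\ge0}4^{di}\exp(-2^{i\theta/4}t^\theta)\le C_\theta\eta^{-2d}e^{-t^\theta}.$$

Work on this event. We have $\sigma(2\eta_iR)\le2^{-9i/20}\sigma(\eta R)$. Also $|u^\pm_{i_*}-u|\le2$ and $H\le\sigma(\eta R)$. Summing along the chains gives
$$T^\ell(u,u_0^+),\ T^\ell(u_0^-,u)\le C(\eta S+t\sigma(\eta R)),$$
with $C$ absolute.

Put $\zeta=(v_0-v)-(u_0-u)\in\frac\eta8D$. Then
$$v_0^--u_0^+=(v-u-g)+(g/2+\zeta),\qquad v-u+g=(v_0^+-u_0^-)+(g/2-\zeta).$$
Moreover $e(g/2\pm\zeta)\le\eta S$ and $|v_0^\mp-u_0^\pm|\le|v-u|+\eta R$. The triangle inequality along $u,u_0^+,v_0^-,v$ gives
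$$T^\ell(u,v)\le e(v-u-g)+\operatorname{err}(v-u).$$
Along $u_0^-,u,v,v_0^+$ it gives
$$T^\ell(u,v)\ge e(v-u+g)-\operatorname{err}(v-u).$$
Since $\ell(g)=|g|$, these are (3.2) and (3.3). $\square$

**Lemma 3.3.** *Keep the notation of Lemma 3.2, and let $H\le S\le R$.*

*(i) Suppose that (3.2) and (3.3) hold on $o+100D$, with $\operatorname{err}\le S/3$ for all pairs. Then for $\beta\in[\eta,3]$, every geodesic from $o$ to $o+\beta x$ lies in $o+4D$.*

*(ii) With probability at least $1-C_\theta\exp(-(cS/\sigma(R))^\theta)$, where $c$ is absolute, $T(o,o+x)\le R+S$ and every geodesic from $o$ to $o+x$ lies in $o+4D$.*

*Proof.* (i) By (3.2), $T(o,o+\beta x)\le\beta R+S/3$. If $o+w$ is on a geodesic and $w\in100D$, then (3.3) gives
$$|w+g|+|\beta x-w+g|\le|(\beta+2\eta)x|+S.$$
By (G2) and (G1), $2w-\beta x\in5D$, so $w\in4D$. The increment of each step lies in $D$, because $H\le S$. Hence the geodesic never leaves $o+4D$.

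(ii) Apply (i) and Lemma 3.2 with $\eta=c$ and $t=cS/\sigma(R)$, for a small absolute $c$. $\square$

## 4. Improving the far tails

**Proposition 4.1.** *There is an absolute $\theta\in(0,\frac14]$, and there are $t_0\ge1$ and $\Omega$ depending only on $d$, with the following property. If $R=|v-u|$, $t\ge t_0$ and $\Omega H\le t\sigma(R)\le R/\Omega$, then*
$$\mathbb P(|X(u,v)|>t\sigma(R)/2)\le e^{1-t^\theta}.$$

*Proof.* Put $x=v-u$ and $S=t\sigma(R)$. Let $k$ be a large absolute integer, and take $\Omega$ large in terms of $k$. In this proof $c$ and $C$ are absolute and do not depend on $k$, while $C'$ may depend on $d,\theta,k$. Put
$$p_1=\exp(-(ck^{9/20}t)^\theta),\qquad p_2=\exp(-(ct/k)^\theta).$$
We show that each tail has probability at most $C'(p_1+p_2^2)$.

*Upper tail.* Put $x_0=x/k$, $s=S/(4k)$ and $D_0=D(x_0,s)$. Choose a linear $\pi$ with $\pi(x)=0$ and $\max_{D_0}\pi=1$, and choose $y\in6D_0$ with $\pi(y)=6$. Let $a_i^\pm=u\pm y+ix_0$.

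Let $\mathcal A^\pm$ be the event that there is no path from $a_6^\pm$ to $a_{k-6}^\pm$ inside $\{z:|\pi(z-u)\mp6|\le4\}$ with cost at most $(k-12)(R/k+s)$. Lemma 3.3(ii), applied to consecutive points $a_i^\pm$, gives $\mathbb P(\mathcal A^\pm)\le C'p_2$. Since $H\le s$, the event $\mathcal A^\pm$ depends only on sites with $|\pi(z-u)\mp6|\le5$. So $\mathcal A^+$ and $\mathcal A^-$ are independent.

The four pairs $(u,a_6^\pm)$ and $(a_{k-6}^\pm,v)$ are at distance at most $18R/k$. By $(\mathrm H_A)$ and (3.1), all four have $X\le S/8$, except with probability $C'p_1$. Also
$$|6x_0+y|+|6x_0-y|\le12(R/k+s).$$
So, except with probability $C'(p_1+p_2^2)$, we have $T(u,v)\le R+ks+S/4=R+S/2$.

*Lower tail.* Let $\ell$ support $x$, and let $D=D(x,kS)$. For $0\le i<k$, call a path from $a$ to $b$ an *$i$-crossing* if $\ell(b-a)\ge R/k-4H$ and the path lies in
$$\{z\in u+4D:\ iR/k+H<\ell(z-u)<(i+1)R/k-H\}.$$
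Let $Y_i$ be $R/k$ minus the infimum of the costs of $i$-crossings. The $Y_i$ are independent. By Lemma 3.3(ii), except with probability $C'p_1$, the geodesic lies in $u+4D$. It then contains an $i$-crossing for each $i$, so $-X(u,v)\le\sum Y_i$.

Apply Lemma 3.2 to $D$, with $\eta=k^{-3}$ and a parameter $t'\le kt$. On its event, all errors are at most $CkS\le R/k$. By (3.3), a crossing with $|b-a|>4R/k$ costs at least $R/k$. Any other crossing costs at least $\ell(b-a)-\operatorname{err}(b-a)$. So, except with probability $C'e^{-(t')^\theta}$,
$$Y_i\le4H+CS/k^2+Ct'k^{-9/20}\sigma(R)\le S/(8k)+Ct'k^{-9/20}\sigma(R).$$
Hence $\mathbb P(Y_i>S/4)\le C'p_1$ and $\mathbb P(Y_i>S/(4k))\le C'p_2$. If $\sum Y_i>S/2$, then one $Y_i$ exceeds $S/4$ or two exceed $S/(4k)$. This has probability at most $C'(p_1+p_2^2)$.

Finally, take $k$ so large that $ck^{9/20}\ge2$. Then take $\theta$ so small that $2(c/k)^\theta\ge3/2$, and then take $t_0$ large. $\square$

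From now on $\theta$ is fixed. We call a scale $R$ **$\Omega$-admissible** if
$$\Omega H\le\sigma(R)\le R/\Omega.$$
By (3.1), every scale within a factor $k$ of an $\Omega$-admissible scale is $(\Omega/k)$-admissible.

## 5. The variance

Let $J$ be an integer, large in terms of $d$, and put
$$N=2^J,\qquad b=N^{10},\qquad Q=b^{4(J+1)},\qquad n_j=Q^{3/4}b^j\quad(0\le j\le J).$$
Thus $n_J=Q/b$ and $\log Q\le CJ^2$. We write $a\lesssim a'$ for $a\le CJ^Ca'$.

**Proposition 5.1.** *Let $g\in\mathbb Z^d\setminus\{0\}$, $x=Qg$, $R=|x|$ and $\Sigma=\sigma(R)$. Suppose that $Q^{1/2-\chi}\le2$ and that $R$ is $Q^2$-admissible. Then some integer $n\in[Q,Q+Q/N]$ satisfies*
$$\operatorname{Var}T(0,ng)\lesssim\Sigma^2/N.$$

The proof takes up this section. Put
$$s(k)=\Sigma\sqrt{k/Q},\qquad F_n=X(0,ng),\qquad\delta_n=\mathbb EF_n\ge0.$$
By (3.1) and the assumption on $\chi$, we have $\sigma(k|g|)\le Cs(k)$ for $1\le k\le500Q$. In particular, $(\mathrm H_A)$ gives $\|F_n\|_{L^4}\le Cs(n)$ for $1\le n\le3Q$. Admissibility gives $H\le s(1)$ and $|g|\ge Q\Sigma\ge Q^3H$.

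### 5.1 Good environments

Let $S=\Sigma\sqrt Q$ and $D=D(x,S)$. Apply Lemma 3.2 with $o=0$, $\eta=1/Q$ and $t=(C\log Q)^{1/\theta}$. Call an environment *good* if (3.2) and (3.3) hold on $100D$, and *bad* otherwise. Then $\mathbb P(\text{bad})\le Q^{-4}$. Since $\eta S=s(1)$,
$$\operatorname{err}(z)\le L\,s(1+|z|/|g|),\qquad\text{where } 1\le L\lesssim1 .$$
All errors are at most $21L\Sigma\le\min(S/3,|g|/4)$. So in a good environment, for $1\le n\le3Q$, we have $|F_n|\lesssim\Sigma$, and the geodesics from $0$ to $ng$ lie in $4D$.

Every random environment below has the law of $\omega$. By Hölder's inequality, an event of probability at most $3Q^{-4}$ contributes at most $C\Sigma Q^{-3}$ to $\mathbb E|F_n|$ and at most $C\Sigma^2Q^{-2}$ to $\mathbb EF_n^2$. So bad environments are negligible in all the moment bounds that follow.

Suppose that $\omega$ and $\tilde\omega$ are good, that $u,v\in4D$, and that $w,w'\in3D$. Combine (3.2) for $\tilde\omega$, the triangle inequality, and (3.3) for $\omega$. This gives the *bridge inequality*
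$$T_{\tilde\omega}(u+w,v+w')\le T_\omega(u,v)+|w'-w-2g|+2|g|+2L\,s\Big(1+\frac{|v-u|+|w'-w|}{|g|}\Big).\tag{5.1}$$

### 5.2 Levels

Let $\ell$ support $x$. Round its coefficients to the nearest multiples of $1/(10d)$. The resulting functional $\ell'$ satisfies $|\ell'(z)-\ell(z)|\le|z|/10$. Define the *level* of a point $z$ by
$$\lambda(z)=\ell'(z)/\ell'(g).$$
Then $\lambda(g)=1$ and $|\lambda(z)|\le2|z|/|g|$. So a step changes the level by less than $\frac1{10}$, and its cost depends only on sites whose level is within $\frac1{10}$ of the levels of its endpoints.

The coefficients of $10d\,\ell'$ are integers of size at most $C\Lambda$. Hence $\ker\lambda$ has a basis of integer vectors of Euclidean length at most $C\Lambda$. Consequently every point of $\ker\lambda$ is within distance $H$ of $\ker\lambda\cap\mathbb Z^d$.

Let $u$ precede $v$ on a geodesic from $0$ to $ng$ in a good environment, where $1\le n\le3Q$. Apply (3.3) to the three pieces and (3.2) to the whole geodesic. Since $e\ge0$, this gives $e(v-u+g)\le|g|$. Therefore
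$$|v-u|\le\ell(v-u)+3|g|\le\ell'(v-u)+\tfrac1{10}|v-u|+3|g|.$$
It follows that
$$|v-u|\le2|g|\,(\lambda(v-u)+4),\qquad\text{and in particular}\quad\lambda(v)\ge\lambda(u)-4.\tag{5.2}$$

### 5.3 Choice of $n$, and slabs

Put $k_j=N^4n_j+2$ for $0\le j<J$, and note that $2k_j\le Q/N^2$.

Let $1\le k\le Q/N^2$. By subadditivity, $\delta_n+\delta_k-\delta_{n+k}\ge0$. By telescoping, the average of this quantity over any $Q/N$ consecutive values of $n\in[1,2Q]$ is at most
$$\delta_k+CkN\Sigma/Q\le Cs(k).$$
Markov's inequality, applied to $J+1$ such quantities, gives an integer $n\in[Q,Q+Q/N]$ with
$$\delta_n-\delta_{n+2}\lesssim s(1),\qquad\delta_{n-2k_j}-\delta_n\lesssim s(k_j)\quad(0\le j<J).\tag{5.3}$$
Fix this $n$, and put $f=F_n$.

Cut the real line into intervals, closed on the left, at the multiples of $n_j$ that lie in $[10,n-10]$. Sorting sites by level gives a partition $\mathcal P_j$ of $\mathbb Z^d$ into at most $CQ/n_j$ *slabs*. Two of them, the *end slabs*, are half-spaces. We call the others *inner slabs*. The partitions are nested, and an inner slab of $\mathcal P_{j+1}$ consists of $b$ slabs of $\mathcal P_j$.

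Let $\operatorname{Var}_I$ denote the variance with respect to $\omega_I=(\omega_z)_{z\in I}$ alone, and put
$$V_j=\sum_{I\in\mathcal P_j}\mathbb E\operatorname{Var}_If .$$

### 5.4 The influence of a slab

**Lemma 5.2.** *Let $I\in\mathcal P_j$, where $0\le j\le J$. Let $\omega,\omega'$ be coupled environments, each with the original law, that agree outside $I$. Then, on an extension of the probability space,*
$$f(\omega')-f(\omega)\le CL\,s(n_j)+Z,\qquad\text{where } Z\ge0\text{ and }\mathbb EZ^2\lesssim s(n_0)^2/b.$$
*In particular, $\mathbb E\operatorname{Var}_If\lesssim s(n_j)^2$.*

*Proof.* Let $a\in[10,n-10]$ be an endpoint of the level interval of $I$. Define $\tilde\omega$ by inserting two levels into $\omega'$ at level $a$:

* $\tilde\omega_z=\omega'_z$ if $\lambda(z)<a$;
* $\tilde\omega_z=\omega'_{z-2g}$ if $\lambda(z)\ge a+2$;
* the remaining $\tilde\omega_z$ are fresh independent variables.

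Then $\tilde\omega$ has the original law.

*Claim.* Suppose that $\omega''$ agrees with $\omega'$ at all levels outside a possibly unbounded interval $[a_-,a_+]$ containing $a$. Let $k$ be the length of $[a_-,a_+]\cap[0,n]$. If $\omega''$ and $\tilde\omega$ are good, then
$$F_{n+2}(\tilde\omega)\le f(\omega'')+CL\,s(1+k).$$

To prove the claim, take a geodesic from $0$ to $ng$ in $\omega''$. Let $u$ be its first point of level at least $a_--1$, and $v$ its last point of level at most $a_++1$. Then $u$ precedes $v$ and $\lambda(v-u)\le k+2$. So $|v-u|\le C(1+k)|g|$ by (5.2). The part of the geodesic before $u$ has the same cost in $\tilde\omega$. So does the part after $v$, once translated by $2g$. Join the two parts using (5.1) with $w=0$ and $w'=2g$. This proves the claim.

Put $Y=F_{n+2}(\tilde\omega)-f(\omega')$. The claim with $\omega''=\omega'$ and $a_\pm=a$ gives $\mathbb EY_+\lesssim s(1)$. By (5.3), also
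$$\mathbb EY_-=\mathbb EY_++\delta_n-\delta_{n+2}\lesssim s(1).$$
Since $|Y|\lesssim\Sigma$ when both environments are good,
$$\mathbb EY^2\lesssim\Sigma\, s(1)=s(n_0)^2Q^{-1/4}\le s(n_0)^2/b.$$

Now use the claim with $\omega''=\omega$ and the closed level interval of $I$. It gives $f(\omega')-f(\omega)\le CL\,s(n_j)+|Y|$ when $\omega$ and $\tilde\omega$ are good. So we may take
$$Z=|Y|+|f(\omega')-f(\omega)|\,\mathbf 1\{\omega\text{ or }\tilde\omega\text{ is bad}\}.$$
For the last assertion, note that $\mathbb E\operatorname{Var}_If=\mathbb E(f(\omega')-f(\omega))_+^2$ when $\omega'$ is obtained by resampling $I$. $\square$

### 5.5 Sliding a slab

In §§5.5–5.7, fix $j<J$. Put
$$m=Nn_j,\qquad k=k_j=N^3m+2,\qquad D_*=D(mg,s(m)).$$
Let $\|\cdot\|_*$ be the norm with unit ball $D_*$. The vector $g$ and all vectors of length at most $H$ lie in $D_*$.

Since $d\ge2$, §5.2 provides $y\in\ker\lambda\cap\mathbb Z^d$ with $N^2/2\le\|y\|_*\le N^2$. By the Hahn–Banach theorem, there is a linear $\pi$ with
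$$\pi(y)=1,\qquad|\pi(z)|\le2N^{-2}\|z\|_*.\tag{5.4}$$
For $0\le i<N$, (G1) gives $iy\in N^3D_*=D((k-2)g,N^3s(m))\subset D$. Thus $|iy|\le2k|g|$ and
$$|(k-2)g+iy|+|(k-2)g-iy|\le2(k-2)|g|+2N^3s(m).\tag{5.5}$$

Let $U$ be an inner slab of $\mathcal P_{j+1}$. Let $\Theta_i\omega$ equal $\omega_{z-iy}$ at sites $z\in U$, and $\omega_z$ at all other sites. The map $\Theta_i$ preserves the law of $\omega$. Put
$$f_i=f\circ\Theta_i,\qquad\bar f_U=\frac1N\sum_{i=0}^{N-1}f_i.$$

**Lemma 5.3.** $\mathbb E(f-\bar f_U)^2\lesssim s(n_{j+1})^2/N$.

*Proof.* Let $[a,a')$ be the level interval of $U$, and put $a''=a'-2k$. Delete the first $k$ and the last $k$ levels of $U$, by setting
$$\omega^-_z=\begin{cases}\omega_z,&\lambda(z)<a,\\ \omega_{z+kg},&a\le\lambda(z)<a'',\\ \omega_{z+2kg},&\lambda(z)\ge a''.\end{cases}$$
This environment has the original law.

Suppose that $\omega^-$ and $\Theta_i\omega$ are good, and take a geodesic from $0$ to $(n-2k)g$ in $\omega^-$. Remove the part between its first point of level at least $a-1$ and its last point of level at most $a+1$. Do the same at $a''$. By (5.2), the two removed parts are disjoint, and the endpoints of each are within distance $C|g|$ of each other.

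Translate the three remaining parts by $0$, $kg+iy$ and $2kg$, respectively. Their costs in $\Theta_i\omega$ equal their original costs in $\omega^-$. Join them using (5.1) twice. By (5.5),
$$Y_i:=f_i(\omega)-F_{n-2k}(\omega^-)\le2N^3s(m)+CL\,s(k)\lesssim N^3s(m).$$
By (5.3), $-\mathbb EY_i=\delta_{n-2k}-\delta_n\lesssim s(k)$. Therefore $\mathbb E|Y_i|\lesssim N^3s(m)$. Since $f_i-f=Y_i-Y_0$,
$$\mathbb E|f_i-f|\lesssim N^3s(m)=N^{-3/2}s(n_{j+1}).$$

Lemma 5.2, applied to $U$ in both directions, gives $|f_i-f|\le CL\,s(n_{j+1})+Z$ with $\mathbb EZ^2\lesssim s(n_0)^2/b$. Hence
$$(f_i-f)^2\le2CL\,s(n_{j+1})|f_i-f|+Z^2.$$
Take expectations and average over $i$. $\square$

### 5.6 The geodesic is usually narrow

A *group* is a set of sites $G=\{z:im\le\lambda(z)<(i+1)m\}$, with $i$ an integer, whose level interval lies in $[10,n-10]$. A group consists of $N$ slabs of $\mathcal P_j$. Each inner slab of $\mathcal P_{j+1}$ is a union of groups.

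Let $\gamma$ be the selected geodesic from $0$ to $ng$. Let $\gamma_G$ be the nonempty set of its points with level in $[im-1,(i+1)m+1]$. Call $G$ *wild* if $\pi(\gamma_G)$ has diameter at least $1$.

**Lemma 5.4.** $\sum_G\mathbb P(G\text{ is wild})\lesssim N^{-2}Q/m$.

*Proof.* It suffices to bound the number of wild groups in a good environment. We may restrict to indices $i$ of one parity. For each such group, mark two points of $\gamma_G$ at which $\pi$ is smallest and largest. By (5.2), $\gamma$ visits these pairs in order of increasing $i$.

The marks cut $\gamma$ into $\nu\le CQ/m$ pieces. By (5.2) again, their increments $z_1,\dots,z_\nu$ have length at most $Cm|g|$. By (3.3), and since $f\le CL\Sigma\le CL(Q/m)s(m)$,
$$\sum_l|z_l+g|\le|(n+\nu)g|+CL(Q/m)s(m).$$
By (G2) and (G1), every signed sum $\sum\pm(z_l+g)$ lies in $CL(Q/m)D_*$. Choose the signs to be those of $\pi(z_l+g)$. Using (5.4) and $g\in D_*$, we get
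$$\sum_l|\pi(z_l)|\le CLN^{-2}Q/m.$$
Each wild group of the chosen parity contributes at least $1$ to this sum. $\square$

### 5.7 The first-order terms are small

Let $U$ be an inner slab of $\mathcal P_{j+1}$. For a slab $I\in\mathcal P_j$ inside $U$, let $\mathcal F_I$ be the $\sigma$-field generated by $\omega_I$ and $\omega_{U^c}$. The spaces $L^2(\mathcal F_I)\ominus L^2(\omega_{U^c})$ are mutually orthogonal. The squared norm of the projection of a function $\varphi$ onto their sum is
$$W_U(\varphi)=\sum_{I\subset U}\mathbb E\operatorname{Var}_I\mathbb E[\varphi\mid\mathcal F_I].$$

**Lemma 5.5.** *Summing over the inner slabs $U$ of $\mathcal P_{j+1}$, we have $\sum_UW_U(f)\lesssim\Sigma^2/N$.*

*Proof.* We have $W_U(f)\le2W_U(\bar f_U)+2\mathbb E(f-\bar f_U)^2$. By Lemma 5.3, the last terms sum to $\lesssim\Sigma^2/N$. It remains to treat $W_U(\bar f_U)$.

Let $\xi$ be uniform on $\{0,\dots,N-1\}$ and independent of $\omega$. Then $\xi$ is also independent of $\Theta_\xi\omega$. In this proof, $\gamma$ and wildness refer to the environment $\Theta_\xi\omega$.

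Fix a group $G\subset U$. Let $a_G$ be the first point of $\gamma_G$, and put
$$\Xi=\lfloor\pi(a_G)\rfloor-\xi\ \in\mathbb Z/N\mathbb Z .$$
Given $\Theta_\xi\omega$, and hence given $\omega_{U^c}$, the variable $\Xi$ is uniform.

For $I\subset G$, put $p_I(l)=\mathbb P(\Xi=l\mid\mathcal F_I)$. The functions $p_I(l)-1/N$ are the projections of $\mathbf 1\{\Xi=l\}$ onto mutually orthogonal spaces. By Bessel's inequality, $\sum_{I\subset G}\mathbb E(p_I(l)-1/N)^2\le1/N$. There are $N$ slabs in $G$ and $N$ values of $l$, so
$$\sum_{I\subset G}\sum_l\mathbb E\,p_I(l)^2\le2.\tag{5.6}$$

Split $I\subset G$ into the $N$ cells
$$I_l=\{z\in I:\lfloor\pi(z)\rfloor\equiv l\bmod N\}.$$
The map $\Theta_\xi$ moves the variables of $I_l$ to $I_{l+\xi}$. Suppose that $G$ is not wild. By (5.4), the only sites $z\in G$ on which the cost of $\gamma$ depends have $|\pi(z)-\pi(a_G)|\le2$. So, outside the event
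$$\mathcal A_l=\{G\text{ is wild}\}\cup\{\Xi-l\in\{0,\pm1,\pm2\}\},$$
changing $\omega$ on $I_l$ does not change the cost of $\gamma$, and hence cannot increase $f_\xi$.

Let $\omega^l$ be $\omega$ with $I_l$ resampled. The environments $\Theta_i\omega$ and $\Theta_i\omega^l$ agree outside $I$. So Lemma 5.2 gives
$$f_\xi(\omega^l)-f_\xi(\omega)\le CL\,s(n_j)\mathbf 1_{\mathcal A_l}+Z,\qquad\mathbb EZ^2\lesssim s(n_j)^2/b .$$
Put $\varphi=\mathbb E[\bar f_U\mid\mathcal F_I]$. Conditioning on $\omega_I$, $\omega^l_I$ and $\omega_{U^c}$ gives
$$\varphi(\omega^l)-\varphi(\omega)\le CL\,s(n_j)\,\mathbb P(\mathcal A_l\mid\mathcal F_I)+Z',\qquad\mathbb E(Z')^2\le\mathbb EZ^2.$$
By the Efron–Stein inequality [9, Theorem 3.1], applied to the $N$ cells,
$$\mathbb E\operatorname{Var}_I\varphi\le\sum_l\mathbb E\big(\varphi(\omega^l)-\varphi(\omega)\big)_+^2\lesssim s(n_j)^2\Big(\sum_l\mathbb E\,p_I(l)^2+N\,\mathbb P(G\text{ is wild})+\frac Nb\Big).$$
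Sum over $I\subset G$ using (5.6), and then over the groups using Lemma 5.4:
$$\sum_UW_U(\bar f_U)\lesssim s(n_j)^2\sum_G\Big(2+N^2\,\mathbb P(G\text{ is wild})+\frac{N^2}b\Big)\lesssim s(n_j)^2\,\frac Qm=\frac{\Sigma^2}N.\qquad\square$$

### 5.8 Proof of Proposition 5.1

Let $U$ be an inner slab of $\mathcal P_{j+1}$. Conditionally on $\omega_{U^c}$, take the Hoeffding decomposition $f=\sum_{\mathcal S}f_{\mathcal S}$. Here $\mathcal S$ ranges over the sets of slabs of $\mathcal P_j$ inside $U$, and
$$f_{\mathcal S}=\prod_{I\in\mathcal S}(1-\mathbb E_I)\prod_{I\subset U,\ I\notin\mathcal S}\mathbb E_I\,f,$$
where $\mathbb E_I$ integrates out $\omega_I$. By orthogonality,
$$\mathbb E\operatorname{Var}_Uf=\sum_{\mathcal S\ne\emptyset}\mathbb Ef_{\mathcal S}^2,\qquad\sum_{I\subset U}\mathbb E\operatorname{Var}_If=\sum_{\mathcal S}\#\mathcal S\cdot\mathbb Ef_{\mathcal S}^2,\qquad W_U(f)=\sum_{\#\mathcal S=1}\mathbb Ef_{\mathcal S}^2.$$
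Consequently
$$2\,\mathbb E\operatorname{Var}_Uf\le\sum_{I\subset U}\mathbb E\operatorname{Var}_If+W_U(f).$$
By Lemma 5.2, the two end slabs contribute $\lesssim s(n_{j+1})^2\le\Sigma^2/b$ to $V_{j+1}$. With Lemma 5.5, we obtain
$$V_{j+1}\le\tfrac12V_j+CJ^C\,\Sigma^2/N\qquad(0\le j<J).$$
Lemma 5.2 also gives $V_0\lesssim\Sigma^2$. By the Efron–Stein inequality and $N=2^J$,
$$\operatorname{Var}f\le V_J\le2^{-J}V_0+2CJ^C\Sigma^2/N\lesssim\Sigma^2/N.\qquad\square$$

## 6. The mean, and the proof of Theorem 2

**Lemma 6.1.** *For each $\delta>0$ there are $\chi_0<\frac12$ and $\Omega$, depending only on $d$ and $\delta$, with the following property. If $\chi\ge\chi_0$, $z\in\mathbb R^d$ and $|z|$ is $\Omega$-admissible, then there are $z^*\in\mathbb Z^d$ and $\beta\in[1,2]$ such that, for all $u\in\mathbb R^d$,*
$$|z^*-\beta z|\le\delta\sigma(|z|),\qquad\mathbb E\big(X(u,u+z)-\Delta(z^*)\big)_-\le\delta\sigma(|z|).$$

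*Proof.* Take $J$ large. Then take $\chi_0<\frac12$ with $Q^{1/2-\chi_0}\le2$, and take $\Omega$ large. Let $g$ be a lattice point nearest to $z/Q$ in Euclidean distance. Then $|Qg|$ is within a factor $2$ of $|z|$, and Proposition 5.1 provides $n$. Put $z^*=ng$ and $\beta=n/Q$, so that $|z^*-\beta z|\le2QH$.

By stationarity, we may assume $u\in[0,1)^d$. Then
$$X(u,u+z)\ge F_Q-CQH\ge F_n-X(Qg,ng)-CQH.$$
Proposition 5.1 gives $\mathbb E|F_n-\Delta(z^*)|\le CJ^CN^{-1/2}\sigma(|z|)$. The hypothesis $(\mathrm H_A)$ gives $\mathbb E|X(Qg,ng)|\le CN^{-9/20}\sigma(|z|)$. Finally, $QH\le Q\sigma(|z|)/\Omega$. $\square$

**Proposition 6.2.** *For each $\delta>0$ there are $\chi_0<\frac12$ and $\Omega$, depending only on $d$ and $\delta$, with the following property. If $\chi\ge\chi_0$ and $R_0=|v-u|$ is $\Omega$-admissible, then $\mathbb E|X(u,v)|\le\delta\sigma(R_0)$.*

*Proof.* Let $k$ be a large integer. We use Lemma 6.1 with $\delta'=k^{-6d-2}$. We take $\Omega$ large enough, in terms of $k$, that the lemma applies at all the scales below. Put
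$$r=k^{-1/8}R_0,\qquad R=kr,\qquad\Sigma=\sigma(R).$$
We will verify the hypothesis of Lemma 2.1 at a scale of order $r$.

Given a unit functional $\ell$, choose $x$ with $\ell(x)=|x|=R$. Put $S=C_3\Sigma$, with $C_3=C_3(d)$ large. Put $D=D(x,S)$, $\eta=k^{-3}$ and $g=\eta x$. By (G4), there is a set $\mathcal N\subset4D$ of at most $Ck^{3d}$ points with $4D\subset\mathcal N+\eta D$.

Each of the following events has probability at least $\frac34$.

1. $T(0,x)\le R+S$, and the geodesic lies in $4D$. This follows from Lemma 3.3(ii).
2. The inequalities (3.2) and (3.3) hold on $100D$, with $t=(C\log k)^{1/\theta}$.
3. $X(a',b')\ge\Delta((b'-a')^*)-\Sigma/k$ for all $a'\in\mathcal N-2g$ and $b'\in\mathcal N+2g$ with $r/2\le|b'-a'|\le2r$. This follows from Lemma 6.1, Markov's inequality and a union bound.

Fix an environment in all three events. In the second, all errors are at most $r/10$, and $\operatorname{err}(z)\le C\Sigma/k$ when $|z|\le4\eta R$.

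Cut the geodesic at its first point with $\ell\ge ir$, for each $0<i<k$. The values of $T^\ell$ on the $k$ pieces sum to at most $S$. So one piece, from $a$ to $b$ say, satisfies
$$T^\ell(a,b)\le S/k,\qquad|\ell(b-a)-r|\le H.$$
By (3.3), $|b-a|\le3r/2$.

Choose $a'\in\mathcal N-2g$ and $b'\in\mathcal N+2g$ such that $a-a'$ and $b'-b$ lie in $2g+\eta D$. By (3.2) and (G3), both $T^\ell(a',a)$ and $T^\ell(b,b')$ are at most $C\Sigma/k$. The vector $z=b'-a'$ satisfies $r/2\le\ell(z)\le|z|\le2r$. By the third event,
$$e(z)+\Delta(z^*)\le T^\ell(a',b')+\Sigma/k\le C\Sigma/k.$$
Both terms on the left are nonnegative, and $e(z^*)\le2e(z)+2|z^*-\beta z|$. Hence, by (3.1),
$$h(z^*)-\ell(z^*)=\Delta(z^*)+e(z^*)\le C\Sigma/k\le Ck^{-1/4}\sigma(r).$$
Also $\ell(z^*)\ge r/4$ and $|z^*|\le5r$.

Since $\ell$ was arbitrary, Lemma 2.1 and $(\mathrm H_A)$ give
$$\bar\Delta(2R_0)\le Ck^{-1/4}\sigma(r)R_0/r+C\sigma(r)\le C\sigma(r)\le Ck^{-1/20}\sigma(R_0).$$
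Now $\mathbb EX(u,v)\le\bar\Delta(2R_0)+CH$. Since $\Delta\ge0$, Lemma 6.1 gives $\mathbb EX(u,v)_-\le\delta'\sigma(R_0)$. We conclude from $\mathbb E|X|=\mathbb EX+2\mathbb EX_-$, by taking $k$ large. $\square$

**Proof of Proposition 3.1.** Take $\theta$ and $t_0$ from Proposition 4.1. Take $\chi\in[\frac9{20},\frac12)$ as allowed by Proposition 6.2 with $\delta=\frac12e^{-t_0}$. Let $\Omega$ be large enough for both propositions, and put $C_1=4\Omega$.

It suffices to show that
$$\mathbb P(|X(u,v)|>t\sigma(R)/2)\le e^{1-t^\theta}\qquad\text{for }t\ge1\text{ and }R=\max(1,|v-u|).$$
If $\sigma(R)\ge2HR^{3/5}$, this follows from (2.3). It also follows from (2.3) if $t\ge R^{1/5}$, because then
$$\frac{t\sigma(R)}{2HR^{3/5}}\ge tR^{-3/20}\ge t^{1/4}\ge t^\theta .$$

In the remaining case, $R^{1/5}\ge R^{3/20}\ge A/(2H)\ge2\Omega H$. So $R=|v-u|$, and
$$\Omega H\le\sigma(R)\le t\sigma(R)\le2HR^{4/5}\le R/\Omega.$$
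For $t\ge t_0$, use Proposition 4.1. For $1\le t\le t_0$, Proposition 6.2 and Markov's inequality bound the probability by $2\delta\le e^{1-t^\theta}$. $\square$

**Proof of Theorem 2.** Put $A_0=C_1H^2$. Start from a large $A$ and apply Proposition 3.1 repeatedly. This gives $(\mathrm H_{A_0})$ for every $\kappa\in(0,1]$. Letting $\kappa\downarrow0$, we get
$$\mathbb P(|X(u,v)|>tA_0r^\chi)\le e^{1-t^\theta}\qquad(r\ge1,\ |v-u|\le r).\tag{6.1}$$
Put $\varepsilon_0=\theta(\frac12-\chi)/4$. For $t\ge1$, consider the event $\{|X(u,v)|>CA_0\,t\,r^{1/2-\varepsilon_0}\}$, with $C$ large.

If $t\le r^{2\varepsilon_0}$, then (6.1) bounds its probability by $\exp(1-r^{2\varepsilon_0})\le e^{1-t}$.

Suppose $t>r^{2\varepsilon_0}$. By (6.1), the median of $X(u,v)$ is $O(A_0r^\chi)$. So (2.2) bounds the probability by $4\exp(-4t^2r^{-2\varepsilon_0})\le e^{1-t}$.

Taking $r=\Lambda n$ completes the proof. $\square$

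## 7. Proof of Theorem 1

In this section $T$ is the passage time of §1.1, and distances are Euclidean. Constants $C,c$ may depend on the model, but exponents depend only on $d$.

### 7.1 Percolation estimates

For every $x\in\mathbb R^d$ and every large $M$, the following hold with probability at least $1-Ce^{-cM}$.

* **(P1)** $B(x,M)$ meets $\mathcal C$.
* **(P2)** Every finite component that meets $B(x,M)$ has diameter at most $M$.
* **(P3)** Any two vertices of $\mathcal C\cap B(x,10M)$ are joined by a path with at most $CM$ edges.
* **(P4)** No *cheap path* meets $B(x,M)$. A cheap path is a self-avoiding path in the graph with $\lfloor M/\rho\rfloor$ edges and weight less than $1$.

For the lattice, (P1)–(P3) are trivial, and (P4) follows from [16, Proposition 5.8]. That result says that if $\mathbb P(\tau=0)<p_c$, then for some $a>0$, the probability that a self-avoiding path from $0$ has at least $k$ edges and weight below $ak$ is exponentially small in $k$.

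For the RGG, (P1) follows from the density estimate of Penrose and Pisztora [18]; see [13, Proposition 2.1]. Properties (P2) and (P3) follow from the Mecke formula and two estimates of Yao, Chen and Guo [21] under the Palm measures; see [13, Lemma 2.3]:

* a vertex $v$ lies in a finite component not contained in $B(v,s)$ with probability at most $Ce^{-cs}$;
* for $s>C\|u-v\|$, vertices $u,v$ are connected and at graph distance greater than $s$ with probability at most $Ce^{-cs}$.

For (P4), the Mecke formula and a Chernoff bound show that the expected number of cheap paths starting in $B(x,2M)$ is at most
$$CM^de^{s}\big(\operatorname{vol}B(0,\rho)\cdot\mathbb Ee^{-s\tau}\big)^{\lfloor M/\rho\rfloor}.$$
By our assumption on $\mathbb P(\tau=0)$, the bracket is less than $1$ for a large fixed $s$.

### 7.2 A local approximation

Let $M$ be a large integer, and put $\Lambda=M^3$. Call an edge *retained* if its component has diameter greater than $M$ and it lies on no cheap path. For $a,b\in\mathbb R^d$ with $\|a-b\|\le M$, put
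$$c(a,b)=\begin{cases}\min(\tau_e,\Lambda)&\text{if }e=\{a,b\}\text{ is a retained edge},\\ \Lambda&\text{otherwise.}\end{cases}$$
Let $T_M$ be the resulting passage time. We check that, after space is scaled by $1/M$, it is a local metric with parameter $\Lambda$.

Let $\omega_z$ record the vertices in the cube $M(z+[0,1)^d)$, relative to its corner, each marked with an i.i.d. sequence of copies of $\tau$. Order points lexicographically. If $a<b$ and $b$ is the $i$-th neighbour of $a$, give the edge $\{a,b\}$ the $i$-th mark of $a$. This realizes the model. Retention is decided within distance $3M$ of an edge, so (L1) holds.

A path of cost less than $1$ uses only retained edges, at their true weights. If its endpoints were at distance at least $M$, its loop erasure would contain a cheap path. This is impossible, so (L2) holds.

Finally, a stretch of steps of cost $\Lambda$ from $a$ to $b$ can be replaced by $\lceil\|a-b\|/M\rceil$ straight steps. By (2.1) and local finiteness, $T_M(u,v)$ is thus a minimum over finitely many sequences of vertices. So it is attained and Borel.

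Now let $n$ be large and $M=\lceil n^\alpha\rceil$, where $\alpha=\alpha(d)\in(0,\frac1{10}]$ is chosen below. Put $p=(2d+10)/\alpha$. Let $\mathcal A_n$ be the event that (P1)–(P4) hold at every $x\in\mathbb Z^d\cap B(0,2n^2)$, and that every edge meeting $B(0,3n^2)$ has weight at most $M$. Then
$$\mathbb P(\mathcal A_n^c)\le Cn^{2d}(e^{-cM}+M^{-p})\le Cn^{-10}.$$
We claim that, on $\mathcal A_n$,
$$T(u,v)\le T_M(u,v)\le T(u,v)+4\Lambda\qquad\text{for }u,v\in B(0,n).\tag{7.1}$$

By (P2) and (P4), the retained edges that meet $B(0,n^2)$ are exactly the edges of $\mathcal C$ that meet it, and their costs are their weights. By (2.1), $T_M(u,v)\le CM^2n$, and a $T_M$-geodesic from $u$ to $v$ stays in $B(0,n^2)$.

Each step $(a,b)$ of this geodesic satisfies $T(a,b)\le c(a,b)$. This is clear for a retained edge. For any other step, (P1) and (P3) give $T(a,b)\le CM^2\le\Lambda$. This proves the first inequality in (7.1).

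By (2.1), a path in $\mathcal C$ from $q(u)$ that leaves $B(0,n^2)$ has weight at least $n^2/(5M)>T(u,v)+1$. So $T(u,v)$ is attained inside that ball, and $T_M(q(u),q(v))\le T(u,v)$. By (P1), $T_M(u,q(u))\le2\Lambda$, and likewise for $v$. This proves (7.1).

### 7.3 Conclusion

Choose $\alpha$ so small that the prefactor $C\Lambda^C$ of Theorem 2 is at most $n^{\varepsilon_0/4}$ for large $n$. Put $\varepsilon=\varepsilon_0/2$. Apply Theorem 2 to $T_M$ with $t=n^{\varepsilon_0/8}$, and take a union bound over pairs of lattice points in $B(0,2n)$. Together with (2.1) and (7.1), this gives a deterministic norm $\mu_n$ such that, with probability at least $1-Cn^{-10}$,
$$\sup_{u,v\in B(0,n)}|T(u,v)-\mu_n(v-u)|\le n^{1/2-\varepsilon}.\tag{7.2}$$

For large $n$, the events (7.2) for $n$ and for $2n$ intersect. By homogeneity,
$$|\mu_n(x)-\mu_{2n}(x)|\le Cn^{-1/2-\varepsilon}\|x\|.$$
So, along powers of $2$, the norms $\mu_n$ converge with error at most $Cn^{-1/2-\varepsilon}\|x\|$. By (7.2) and the Borel–Cantelli lemma, the limit is the time constant $\mu$. This proves (a) for large powers of $2$, and hence for all $n\ge1$.

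By (a) and the Borel–Cantelli lemma, almost surely $|T(0,x)-\mu(x)|\le Cn^{1/2-\varepsilon}$ on $B(0,n)$ for all large $n$. In particular, for large $t$, both $\{x:T(0,x)\le t\}$ and $t\mathcal B$ lie in $B(0,Ct)$. Taking $n=Ct$ gives (b).

For (c), let $n=\|x\|$. Apply (P1) and (P3) with all large $M\ge n$. They show that the graph distance between $q(0)$ and $q(x)$ has $L^4$ norm at most $Cn$. Conditioning on the graph and using Minkowski's inequality gives $\|T(0,x)\|_{L^4}\le Cn$. By (a) and the Cauchy–Schwarz inequality,
$$\mathbb E\big(T(0,x)-\mu(x)\big)^2\le Cn^{1-2\varepsilon}+Cn^2n^{-5}.$$
This proves both bounds in (c).

For (d), let $n=\|x\|$ be large, and work on the event that the bound in (a) holds on $B(0,4n)$. For the RGG, $\mu$ is a multiple of the Euclidean norm. So every vertex $w\in B(0,4n)$ of a geodesic from $q(0)$ to $q(x)$ satisfies
$$\|w\|+\|x-w\|\le n+Cn^{1/2-\varepsilon}.$$
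Hence $w$ is within distance $Cn^{3/4-\varepsilon/2}$ of $[0,x]$. By (P1), $q(0)\in B(0,n)$ except with probability $Ce^{-cn}$. Since edges have length at most $\rho$, the geodesic then never leaves this neighbourhood of the segment. $\square$

## References

1. K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997), 30–55.
2. S. Armstrong, A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.
3. S. Armstrong, A. Bou-Rabee, Curvature and variance in lattice first-passage percolation, preprint (2026), github.com/nitromannitol/FPP-variance; cited as described in [2].
4. A. Auffinger, M. Damron, J. Hanson, *50 Years of First-Passage Percolation*, AMS, 2017.
5. R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143.
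6. R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.
7. M. Benaïm, R. Rossignol, Exponential concentration for first passage percolation through modified Poincaré inequalities, *Ann. Inst. H. Poincaré Probab. Statist.* 44 (2008).
8. I. Benjamini, G. Kalai, O. Schramm, First passage percolation has sublinear distance variance, *Ann. Probab.* 31 (2003), 1970–1978.
9. S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.
10. C. F. Coletti, L. R. de Lima, A. Hinsen, B. Jahnel, D. Valesin, Limiting shape for first-passage percolation models on random geometric graphs, *J. Appl. Probab.* 60 (2023); arXiv:2109.07813.
11. M. Damron, J. Hanson, P. Sosoe, Sublinear variance in first-passage percolation for general distributions, *Probab. Theory Related Fields* 163 (2015).
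12. M. Damron, N. Kubota, Rate of convergence in first-passage percolation under low moments, *Stochastic Process. Appl.* 126 (2016).
13. L. R. de Lima, D. Valesin, Speed of convergence and moderate deviations of FPP on random geometric graphs, arXiv:2411.02046.
14. S. Ganguly, M. Hegde, Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry, *Probab. Theory Related Fields* 186 (2023).
15. O. Garet, R. Marchand, Moderate deviations for the chemical distance in Bernoulli percolation, *ALEA* 7 (2010).
16. H. Kesten, Aspects of first passage percolation, *Lecture Notes in Math.* 1180, Springer, 1986.
17. H. Kesten, On the speed of convergence in first-passage percolation, *Ann. Appl. Probab.* 3 (1993), 296–338.
18. M. Penrose, A. Pisztora, Large deviations for discrete and continuous percolation, *Adv. Appl. Probab.* 28 (1996).
19. M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* 81 (1995).
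20. R. Tessera, Speed of convergence in first passage percolation and geodesicity of the average distance, *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018).
21. C.-L. Yao, G. Chen, T.-D. Guo, Large deviations for the graph distance in supercritical continuum percolation, *J. Appl. Probab.* 48 (2011).
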